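\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\GL}{GL}
\newcommand\gen[1]{\langle#1\rangle}
\newcommand\nsgp{\trianglelefteq}
\newcommand\eps{\epsilon}

\begin{document}
\title{The growth gap for residually soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated residually soluble group whose growth is at most $\exp(n^\beta)$ for some $\beta<1/2$ is virtually nilpotent. This raises the exponent $1/4$ of Eberhard and Maini to the one predicted by Grigorchuk's Gap Conjecture, leaving only the endpoint open in this class. The main new tool is a family of laws of length $m^{1+o(1)}$ for transitive soluble groups of degree $m$. We also prove a stretched exponential lower bound, valid at every radius, for all insoluble residually soluble groups.
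\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $X$. Write $\ell_X(g)$ for the word length of $g\in G$, and $\ell_X(Y)$ for the largest length of an element of a finite set $Y$. The \emph{growth function} $\gamma_X(n)$ counts the elements of length at most $n$. As usual, $f\preceq g$ means that $f(n)\le Cg(Cn)$ for some constant $C$, and $f\prec g$ means that $f\preceq g$ but $g\not\preceq f$.

By Gromov's theorem~\cite{Gromov}, the groups of polynomial growth are the virtually nilpotent groups. All other soluble groups grow exponentially~\cite{Milnor,Wolf}, but Grigorchuk~\cite{Gri84} constructed groups whose growth is neither polynomial nor exponential. His Gap Conjecture~\cite{Gri91} is the case $\beta=1/2$ of the following statement.

\begin{conjecture}[$\Gap(\beta)$]
Every finitely generated group with $\gamma_X(n)\prec\exp(n^\beta)$ is virtually nilpotent.
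\end{conjecture}

For general groups this is open for every $\beta>0$; see \cite{BTY,EMST} for recent reductions. Grigorchuk~\cite{Gri89} and Lubotzky and Mann~\cite{LM} proved $\Gap(1/2)$ for residually nilpotent groups. For residually soluble groups, Wilson~\cite{Wil05,Wil11} obtained the exponent $1/6$. Eberhard and Maini~\cite{EM} then obtained every exponent $\beta<1/4$, which as far as we know is the best result to date. We reach every exponent below the conjectured one.

\begin{theorem}[$\Gap(1/2-\eps)$ for residually soluble groups]\label{thm:main}
Let $G=\gen X$ be a finitely generated residually soluble group. If $\gamma_X(n)\preceq\exp(n^\beta)$ for some $\beta<1/2$, then $G$ is virtually nilpotent. Equivalently, either $G$ is virtually nilpotent or
\[
\limsup_{n\to\infty}\frac{\log\log\gamma_X(n)}{\log n}\ge\frac12 .
\]
\end{theorem}

We do not prove the endpoint $\beta=1/2$. Note also that Theorem~\ref{thm:main}, like its predecessors, bounds the growth from below only along a sequence of radii. Whether there is a stretched exponential bound at all radii was left open in \cite[Section~5]{EM}. A separate and much shorter argument gives one.

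\begin{theorem}\label{thm:uniform}
There is an absolute constant $c_0>0$ such that, if $G=\gen X$ is finitely generated, residually soluble and not soluble, then $\gamma_X(n)\ge\exp(c_0n^{1/8.16})$ for all $n\ge1$.
\end{theorem}

The framework for Theorem~\ref{thm:main} is that of Wilson and of Eberhard and Maini. The problem is to find short elements in a self-centralizing chief factor $V$ of large rank $n$. In \cite{EM} iterated commutators give elements of length $O(n^3)$. We find elements of length $n^{1+o(1)}$.

To do so we descend through the block systems of a permutation action of degree at most $n$, paying a factor of about $m^{1+\eps}$ in length each time the number of blocks is multiplied by $m$. Neither commutators nor powers alone are cheap enough. For the iterated wreath product $S_4\wr\cdots\wr S_4$ of degree $m$, the derived word has length $m^3$ and the exponent is $m^{\log_412}$. However, each single cycle of a permutation has length at most $m$, and a suitable commutator of several powers can deal with all cycles at once. This gives a law of nearly linear length (Section~\ref{sec:laws}). The law cannot hold in a group of large Fitting height, so in such a group it produces a nontrivial element. Where the Fitting height is small we instead meet a large nilpotent action, and we cross it with a single power (Sections~\ref{sec:nilp} and~\ref{sec:descent}).

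\section{Generators of normal subgroups}

For $H\le G$ let $L(H)$ be the least $L$ such that $H$ is generated by elements of length at most $L$. Lengths in a quotient of $G$ refer to the image of $X$. The next lemma is the generalized Milnor lemma of \cite[Section~3]{EM}. It applies equally in quotients of $G$, whose growth is no larger.

\begin{lemma}\label{lem:chain}
Let $G=\gen X$ and $k\ge1$.
\begin{enumerate}[(a)]
\item If $H_0<\dots<H_k$ are subgroups and each $H_i\setminus H_{i-1}$ contains an element of length at most $L$, then $\gamma_X(kL)\ge2^k$.
\item If $Y$ is finite and $\gamma_X(k(\ell_X(Y)+2k))<2^k$, then $L(\gen{Y^G})\le\ell_X(Y)+2k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Call the elements $y_i$. The products $y_1^{e_1}\cdots y_k^{e_k}$ with $e_i\in\{0,1\}$ are distinct, since membership of $H_{k-1}$ determines $e_k$, and so on.

(b) Let $H_i=\gen{y^g:y\in Y,\ \ell_X(g)\le i}$. By (a), $H_i=H_{i+1}$ for some $i<k$, and then $H_i$ is normal.
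\end{proof}

\begin{definition}
The group $G=\gen X$ has \emph{Milnor constant} $A\ge1$ if $L(\gen{Y^G})\le A\,\ell_X(Y)$ for every finite $Y\subseteq G$.
\end{definition}

This property passes to quotients. It implies that $L(N')\le4A\,L(N)$ for $N\nsgp G$, because $N'$ is the normal closure of the commutators of generators of $N$.

\begin{corollary}\label{cor:milnor}
If $\gamma_X(n)\preceq\exp(n^\beta)$ with $\beta<1/2$, then $G$ has a Milnor constant.
\end{corollary}
\begin{proof}
There is $k_0\ge1$ such that $\gamma_X(3k^2)<2^k$ for all $k\ge k_0$. Apply Lemma~\ref{lem:chain}(b) with $k=k_0\ell_X(Y)$.
\end{proof}

A minimal normal subgroup $V$ of a finite soluble group $Q$ is elementary abelian. Its \emph{rank} is its dimension, and it is \emph{self-centralizing} if $C_Q(V)=V$. The following result goes back to Wilson~\cite{Wil05} and rests on \cite{Gri89,LM}. In this form it is \cite[Theorem~2.6]{EM}.

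\begin{theorem}\label{thm:wilson}
Let $G=\gen X$ be finitely generated and residually a finite soluble group. Suppose that the self-centralizing minimal normal subgroups of the finite soluble quotients of $G$ have bounded rank. Then either $G$ is virtually nilpotent or $\gamma_X(n)\succeq\exp(n^{1/2})$.
\end{theorem}

Our work lies in the case of unbounded rank, for which we prove the following.

\begin{theorem}\label{thm:finite}
For all $A\ge1$ and $\eps>0$ there is $n_0$ with the following property. Let $Q=\gen X$ be a finite soluble group with Milnor constant $A$, and let $V$ be a self-centralizing minimal normal subgroup of rank $n\ge n_0$. Then $L(V)\le n^{1+\eps}$.
\end{theorem}

We will use these known facts about finite groups.
\begin{enumerate}[(F1)]
\item A soluble linear group of degree $a$ has derived length less than $5\log_9a+6$ \cite{Newman}. Hence so does a soluble permutation group with orbits of size at most $a$.
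\item A primitive soluble permutation group of degree $d$ has order at most $d^4$ \cite{Palfy,TWolf}. It is affine, so by (F1) its derived length is $O(\log\log2d)$.
\item A primitive soluble subgroup of $\GL_a(q)$, $q$ prime, has a cyclic normal subgroup of index $\exp(O(\log^2a))$, and has derived length $O(\log\log3a)$. This follows from Suprunenko's structure theorem~\cite{Sup} (see \cite[Theorem~4.3]{EM}) and (F1).
\item If $H=\gen{t_1,\dots,t_r}$ is finite, then every element of $H'$ is a product of $O(r^4)$ conjugates in $H$ of the elements $t_i^{\pm1}$ \cite[Theorem~1.2]{NS}.
\item The Fitting height of a finite soluble group is bounded in terms of its exponent~\cite{HH}. Every left Engel element of a finite group lies in the Fitting subgroup~\cite{Baer}.
\item If a finite soluble group $S$ is generated by the conjugates of $t$, and $U$ is a nontrivial irreducible $S$-module, then $\dim C_U(t)\le\frac34\dim U$ \cite[Lemma~3.4]{FGG}.
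\end{enumerate}

Finally we fix some notation for a group $P$ acting transitively on a finite set. A \emph{system} is a $P$-invariant partition. We write $\Sigma\le\Pi$ if $\Pi$ refines $\Sigma$, and then put $|\Pi:\Sigma|=|\Pi|/|\Sigma|$. The group induced on $\Sigma$ by $N\le P$ is denoted by $N^\Sigma$. The stabilizer $P_\alpha$ of a block $\alpha\in\Sigma$ induces a transitive group on the $|\Pi:\Sigma|$ blocks of $\Pi$ inside $\alpha$. We call it the \emph{local group} $P(\Sigma,\Pi)$; up to isomorphism it does not depend on $\alpha$. It is primitive if $\Pi$ \emph{covers} $\Sigma$, that is, if $\Sigma<\Pi$ and no system lies strictly between them. If $N$ acts trivially on $\Sigma$, then $N^\Pi$ embeds in a direct power of $P(\Sigma,\Pi)$.

\section{Short laws}\label{sec:laws}

A short law is useful to us only if we can make it take a nontrivial value in a larger group. This motivates the following definition.

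\begin{definition}
A word $w$ is \emph{admissible} if there is $h$ such that $w$ is not a law in any finite soluble group of Fitting height at least $h$.
\end{definition}

For example, the $r$th derived word, of length $4^r$, is admissible. The aim of this section is to prove the following.

\begin{theorem}\label{thm:law}
For every $\eps>0$ there is $C$ such that every transitive soluble group of degree $m$ satisfies an admissible law of length at most $Cm^{1+\eps}$.
\end{theorem}

Write $F_h(W)$ for the $h$th term of the upper Fitting series of $W$. The counting argument in the next proof is that of Flavell, Guest and Guralnick \cite[Lemma~3.5]{FGG}. We repeat it because their lemma is stated for elements of prime order.

\begin{lemma}\label{lem:conj}
There is an absolute constant $c$ with the following property. If $W$ is a finite soluble group and $t\in W\setminus F_h(W)$, then $W$ has a subgroup of Fitting height at least $h$, each element of which is a product of at most $c$ conjugates of $t^{\pm1}$.
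\end{lemma}
\begin{proof}
Call $S\le W$ \emph{good} if it is generated by five conjugates $t_1,\dots,t_5$ of $t$ that are conjugate to one another in $S$. It suffices to find a good subgroup $S$ of height greater than $h$, for then $S'$ is as required by (F4).

A good subgroup $\bar S$ of a quotient is the image of a good subgroup. Indeed, lift its first generator to a conjugate $t_1$ of $t$, and take a subgroup that is minimal subject to containing $t_1$ and mapping onto $\bar S$.

We use induction on $h$. For $h=0$ take $S=\gen t$. For $h>0$, induction gives a good $S$ whose image in $W/F_1(W)$ has height at least $h$. We may assume that $S$ has height exactly $h$. The last nontrivial term $R$ of the lower nilpotent series of $S$ is then nilpotent and not contained in $F_1(W)$. So for some prime $q$ the group $P=O_q(R)$ is not contained in $O_q(W)$. The intersection of the centralizers of the $q'$-chief factors of $W$ has a normal Sylow $q$-subgroup, so $P$ acts nontrivially on one of these factors. By coprime action it acts nontrivially on an irreducible $S$-section $U=U_1/U_2$ of that factor. Since $P\nsgp S$, we have $C_U(P)=1$ and $[U,P]=U$.

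Now work in $\tilde S=SU_1/U_2$. The term of its lower nilpotent series that corresponds to $R$ contains $PU$, so $\tilde S$ has height greater than $h$. For $u_1,\dots,u_5\in U$, the group $\gen{t_1^{u_1},\dots,t_5^{u_5}}$ is either $\tilde S$ or a complement to $U$. Every complement is the normalizer of a Sylow $q$-subgroup of $PU$, so there are at most $|U|$ complements. Each of them contains at most one tuple $(t_i^{u_i})_i$. But by (F6) there are at least $|U|^{5/4}$ tuples. Hence some tuple generates $\tilde S$, which is therefore good and lifts to a good subgroup of $SU_1$.
\end{proof}

Given words $w_1$ and $w_2$, form $w_2*w_1$ by replacing each variable of $w_2$ with a product
\[
w_1(\mathbf x_1)w_1(\mathbf y_1)^{-1}\cdots w_1(\mathbf x_c)w_1(\mathbf y_c)^{-1}
\]
in its own set of new variables. The length of $w_2*w_1$ is at most $2c|w_1||w_2|$. If $w_1$ is a law in $P^\Sigma$ and $w_2$ is a law in $P(\Sigma,\Pi)$, then $w_2*w_1$ is a law in $P^\Pi$.

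\begin{lemma}\label{lem:admissible}\leavevmode
\begin{enumerate}[(a)]
\item If $w_1$ and $w_2$ are admissible, then so is $w_2*w_1$.
\item For positive integers $k_i$, the left-normed commutator $[y,x^{k_1},\dots,x^{k_T}]$ is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $h_1,h_2$ be as in the definition, and let $W$ have height at least $h_1+h_2$. Then $w_1$ has a value $t\notin F_{h_2}(W)$. Each element of the subgroup given by Lemma~\ref{lem:conj} is a value of the displayed product, and $w_2$ is not a law in that subgroup.

(b) Suppose that the word is a law in $W$, and let $k=k_1\cdots k_T$. For $x\in W$, the operator $\prod_i(x^{k_i}-1)$ annihilates every chief factor of $W$, and hence so does $(x^k-1)^T$. Thus $x^k$ is a left Engel element. By (F5), the exponent of $W/F_1(W)$ divides $k$, and the height of $W$ is bounded in terms of $k$.
\end{proof}

Commutators of several powers, which vanish as soon as one of the powers does, are a standard source of laws; see \cite{Hadad,KT}. Here different powers will vanish on different cycles of the same permutation. For this to help, the other entries of the commutator must preserve those cycles, and we arrange this by working a few levels at a time.

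\begin{lemma}\label{lem:engel}
For $D\ge2$ and $\eps>0$ there is $C(D,\eps)\ge1$ with the following property. Let $P$ be a transitive soluble group of degree $m$. Let $\Sigma_0<\dots<\Sigma_s$ be a maximal chain of systems, and put $d_j=|\Sigma_j:\Sigma_{j-1}|$. Then $P$ satisfies an admissible law of length at most
\[
C(D,\eps)\,m^{1+\eps}\prod_{d_j>D}d_j^4 .
\]
\end{lemma}
\begin{proof}
We may assume $m\ge2$, and it is enough to obtain the exponent $1+5\eps$. Let $\Gamma_j=P(\Sigma_{j-1},\Sigma_j)$. Call $j$ \emph{small} if $d_j\le D$, and let $f$ be the product of $|\Gamma_j|$ over the other indices.

Consider the integers up to $m$ that have no prime factor greater than $D$. Round each exponent in their prime factorizations up to a multiple of $b=\lceil\eps\log_2m/(2D)\rceil$. This multiplies them by at most $4^{D(b-1)}\le m^\eps$. We obtain a set $\mathcal K$ of at most $(2D/\eps+2)^D$ integers, all at most $m^{1+\eps}$, such that each of the original integers divides a member of $\mathcal K$.

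Choose greedily $0=j_0<\dots<j_r=s$, with $r\le1/\eps+1$, so that the product of the $d_j$ over the small $j\in(j_{i-1},j_i]$ is at most $Dm^\eps$. Let $e_i$ be the product of $|\Gamma_j|$ over the same indices. By (F2), $e_i\le D^4m^{4\eps}$. Define
\[
y_0=y,\qquad y_i=[y_{i-1},x^{k_1e_if},\dots,x^{k_ue_if}],\qquad\text{where }\mathcal K=\{k_1,\dots,k_u\}.
\]
The word $y_r$ is admissible by Lemma~\ref{lem:admissible}(b). Its length is at most $2^{ru+2}D^4m^{1+5\eps}f$, and $ru$ is bounded in terms of $D$ and $\eps$.

It remains to show by induction that, for $x,y\in P$, the element $y_i$ acts trivially on $\Sigma_{j_i}$. The length of a cycle of $x$ on $\Sigma_j$ has the form $c_1\cdots c_j$. Here $c_1\cdots c_{j-1}$ is the length of the cycle it lies over in $\Sigma_{j-1}$, and $c_j$ is a cycle length of an element of $\Gamma_j$. In particular $c_j\le d_j$ and $c_j$ divides $|\Gamma_j|$.

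Fix a cycle $O$ of $x$ on $\Sigma_{j_{i-1}}$, and let $\tilde O$ be the set of blocks of $\Sigma_{j_i}$ contained in members of $O$. The product of the $c_j$ over the small $j\le j_{i-1}$ depends only on $O$, and it divides some $k\in\mathcal K$. Hence $x^{ke_if}$ acts trivially on $\tilde O$. By induction $y_{i-1}$ fixes each member of $O$, so $\tilde O$ is invariant under $\gen{x,y_{i-1}}$. Therefore $y_i$ acts trivially on $\tilde O$. Since $O$ was arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Again it suffices to obtain the exponent $1+5\eps$. By (F2), a primitive soluble group of degree $d$ satisfies a derived word of length at most $\phi(d)=(\log2d)^{O(1)}$. Choose $2=D_0<D_1<\cdots$ such that
\[
(2c)^2\,C(D_i,\eps)\,\phi(d)\le d\qquad\text{for all }d>D_{i+1}.
\]
Given $P$, take a maximal chain as in Lemma~\ref{lem:engel}. For some $i<\lceil1/\eps\rceil$, the product of those $d_j$ that lie in $(D_i,D_{i+1}]$ is at most $m^\eps$.

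Call $j$ \emph{large} if $d_j>D_{i+1}$. If there are $b$ large indices, they divide the other indices into at most $b+1$ intervals. Use a derived word for each large index, and use Lemma~\ref{lem:engel} with $D=D_i$ for the local group of each interval. Composing these words with $*$ gives an admissible law for $P$. Its length is at most
\[
C(D_i,\eps)\,m^{4\eps}\prod_{j\text{ not large}}d_j^{1+\eps}\prod_{j\text{ large}}(2c)^2C(D_i,\eps)\phi(d_j)\le C(D_i,\eps)\,m^{1+5\eps}.\qedhere
\]
\end{proof}

\section{Nilpotent actions}\label{sec:nilp}

We need three lemmas for the case of small Fitting height. The first produces nilpotent actions.

\begin{lemma}\label{lem:nilp}
Let $W$ be a soluble permutation group with orbits of size at most $m$. If $W$ has a nilpotent normal subgroup $F$ with the same orbits, then $W^{(r)}$ is nilpotent for some $r=O(\log\log2m)$.
\end{lemma}
\begin{proof}
We may assume that $W$ is transitive, so that $W=FW_\alpha$ for a point $\alpha$. Take a maximal chain $F_\alpha=E_0<\dots<E_s=F$ of $W_\alpha$-invariant subgroups. As $F$ is nilpotent, $E_{i-1}\nsgp E_i$ and $E_i/E_{i-1}$ is elementary abelian, of rank at most $\log_2m$. By (F1), $D=W_\alpha^{(r)}$ centralizes all these factors for some $r=O(\log\log2m)$.

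Let $x\in D$ be a $q$-element, and let $P=O_p(F)$ with $p\ne q$. Coprime action along the chain $(P\cap E_i)$ gives $P=C_P(x)P_\alpha$, so $[P,x]\le P_\alpha$. But $[P,x]$ is normal in the transitive group $F$, so it is trivial. Thus $D$ induces a $p$-group on $O_p(F)$ for every $p$. Also $D$ acts faithfully on $F$, because it fixes $\alpha$. Hence $D$ is nilpotent, and $FD$ is the direct product of the groups $O_p(F)O_p(D)$. Finally $W^{(r)}\le FD$.
\end{proof}

The second lemma is a form of the augmentation ideal argument that underlies \cite{Gri89}.

\begin{lemma}\label{lem:poly}
Let $H=\gen T$ be a $p$-group of permutations with orbits of size at most $m$. If the exponent of $H$ does not divide $k$, then $u^k\ne1$ for some $u$ with $\ell_T(u)<m$.
\end{lemma}
\begin{proof}
Restricting to a suitable orbit, we may regard $H$ as a unitriangular subgroup of $\GL_m(p)$. Let $u=t_1\cdots t_l$ be a shortest word with $u^k\ne1$. The matrix-valued polynomial
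\[
f(\xi_1,\dots,\xi_l)=\Big(\prod_{i=1}^l\big(1+\xi_i(t_i-1)\big)\Big)^k-1
\]
has degree less than $m$. By minimality it vanishes at all points of $\{0,1\}^l$ except $(1,\dots,1)$. Its alternating sum over $\{0,1\}^l$ is therefore nonzero, which forces its degree to be at least $l$.
\end{proof}

The third lemma finds a short witness that a group is not a $p$-group.

\begin{lemma}\label{lem:nonp}
Let $\Gamma$ be a finite soluble group of derived length at most $r$. Let $U\le Z$ be normal subgroups such that $U$ has prime-power order, $Z/U$ is cyclic, and $|\Gamma:Z|\le2^b$ for an integer $b$. If $Y\subseteq\Gamma$ and $\gen Y$ is not a $p$-group, then some word of length at most $(2b+8)^r$ in $Y$ is not a $p$-element.
\end{lemma}
\begin{proof}
If $U$ is a $p$-group we factor it out, so assume that $U$ is a $p'$-group. The hypotheses pass to subgroups, so assume that $\Gamma=\gen Y$, and use induction on $r$. We may suppose that $Y$ consists of $p$-elements. Then $\Gamma'$ is not a $p$-group.

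Let $D_i=\gen{[y,y']^x:y,y'\in Y,\ \ell_Y(x)\le i}$. It suffices to show that $D_{b+2}$ is not a $p$-group, since it lies in $\Gamma'$ and its generators have length at most $2b+8$. Suppose that it is. For some $i\le b$ we have $D_iZ=D_{i+1}Z$. With bars denoting images modulo $U$, this gives $\bar D_{i+1}=\bar D_i(\bar D_{i+1}\cap\bar Z)$. The second factor is normal in $\bar\Gamma$ because $\bar Z$ is cyclic, and each $y\in Y$ conjugates the first factor into $\bar D_{i+1}$. So $\bar D_{i+1}$ is normal, and $\bar D_{i+2}=\bar D_{i+1}$. Since $D_{i+2}\cap U=1$, it follows that $D_{i+2}=D_{i+1}$. This subgroup is then normal and equal to $\Gamma'$, a contradiction.
\end{proof}

\section{Descent through block systems}\label{sec:descent}

We now prove Theorem~\ref{thm:finite}. Fix $A$ and $0<\eps<1$, let $Q$ and $V$ be as in the theorem, and assume throughout that $n$ is large in terms of $A$ and $\eps$. It is enough to show that $L(V)\le n^{1+4\eps}$. Put
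\[
\lambda=\log\log n,\qquad\Lambda=e^{\lambda^3},\qquad\Phi=e^{\lambda^4},\qquad\Theta=e^{\lambda^5},\qquad E=e^{\lambda^{11}}.
\]
The last four quantities are $n^{o(1)}$, and each exceeds any fixed power of the one before.

Since $V$ is self-centralizing, it lies in every nontrivial normal subgroup of $Q$, it is the only nontrivial nilpotent normal subgroup, and it has a complement $Q_0$. Choose a decomposition $V=\bigoplus_{\alpha\in\Omega}V_\alpha$ permuted by $Q_0$, with as many nonzero summands as possible. Then $Q$ acts transitively on $\Omega$, and $|\Omega|\le n$. The stabilizer of $\alpha$ in $Q_0$ induces a primitive irreducible group $J_\alpha$ on $V_\alpha$. Thus $Q_\alpha$ maps onto $\Gamma_\alpha=V_\alpha\rtimes J_\alpha$, and the kernel of $Q$ on $\Omega$ embeds in $\prod_\alpha\Gamma_\alpha$. By (F3), this kernel has derived length $O(\lambda)$. All systems below are systems for the action on $\Omega$, and we identify $\Omega$ with the finest one.

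\begin{definition}
A \emph{pair} $(N,\Sigma)$ consists of a system $\Sigma$ and a nontrivial normal subgroup $N$ of $Q$ that acts trivially on $\Sigma$. Its \emph{cost} is
\[
\kappa(N,\Sigma)=\max\{L(N)/|\Sigma|,\,E\}.
\]
\end{definition}

We want to refine $\Sigma$ while the cost grows slowly. The crudest way is to take commutators. For $1\ne N\nsgp Q$, the subgroup $N^{(r)}V$ is the last nontrivial one among $N,N',\dots,N^{(r)}$. Hence
\begin{equation}\label{eq:derived}
L(N^{(r)}V)\le(4A)^rL(N).
\end{equation}
By (F1) and (F2) we can fix a constant $B=B(A)\ge1$ with the following properties. If a soluble permutation group with orbits of size at most $m$ has derived length $r$, then $(4A)^r\le m^B$. If the group is primitive of degree $m$, then $(4A)^r\le(\log2m)^B$.

\begin{lemma}\label{lem:moves}
Let $(N,\Sigma)$ be a pair of cost $\kappa$. Let $\Pi\ge\Sigma$ and $m=|\Pi:\Sigma|$.
\begin{enumerate}[(a)]
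\item There is a pair $(N^*,\Pi)$ with $N^*\le N$ and $L(N^*)\le m^BL(N)$.
\item If $\Pi$ covers $\Sigma$, there is a pair $(N^*,\Pi)$ with $L(N^*)\le(\log2m)^BL(N)\le\Lambda L(N)$.
\item Let $m\le\Theta$ and $\alpha\in\Sigma$. Suppose that $u$ is a product of $r$ conjugates under $Q_\alpha$ of elements of $N$ of length at most $L(N)$. Then some $\tilde u\in N$ with $\ell_X(\tilde u)\le3r\kappa|\Sigma|$ acts in the same way as $u$ on the blocks of $\Pi$ inside $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from \eqref{eq:derived}.

For (c), Schreier's lemma gives $L(Q_\alpha)\le2|\Sigma|$. The local group $W=Q(\Sigma,\Pi)$ has exponent at most $m^4$ by (F2), and $\log_2|W|\le m^2$. So each abelian section of $W$ has diameter at most $m^6$ with respect to any generating set. Applying Schreier's lemma along the derived series, we see that $W$ has diameter at most $(3m^6)^{O(\log m)}=e^{O(\lambda^{10})}$. Thus every element of $W$ is induced by an element of $Q_\alpha$ of length at most $E|\Sigma|$. Replace each conjugating element in $u$ by such an element.
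\end{proof}

Next we cross a large action of a $p$-group.

\begin{lemma}\label{lem:cross}
Let $(N,\Sigma)$ be a pair of cost $\kappa$ with $|\Omega:\Sigma|>\Theta$. Suppose that $\Pi\ge\Sigma$, that $N^\Pi$ is a $p$-group, and that $\mu=|\Pi:\Sigma|$ satisfies $\Lambda^{5/\eps}\le\mu\le\Phi$. Then there is a pair $(N^*,\Sigma^*)$ with $\Sigma^*\ge\Pi$ whose cost is at most $|\Sigma^*:\Sigma|^\eps\kappa$.
\end{lemma}
\begin{proof}
If $N$ is a $p$-group then $N=V$, and we take $(V,\Omega)$. Assume that it is not. Let $\Sigma=\Sigma_0<\dots<\Sigma_s=\Omega$ be an unrefinable chain containing $\Pi$, and put $m_i=|\Sigma_i:\Sigma|$. Let $T$ be a generating set of $N$ with $\ell_X(T)=L(N)$.

We first find a few members of $T$ that do not generate a $p$-group. Let $j$ be maximal such that $N^{\Sigma_j}$ is a $p$-group, and let $\alpha\in\Sigma_j$. Put $\Gamma=Q(\Sigma_j,\Sigma_{j+1})$ if $j<s$, and $\Gamma=\Gamma_\alpha$ if $j=s$. In either case the image of $N_\alpha$ in $\Gamma$ is not a $p$-group. By (F2) or (F3), Lemma~\ref{lem:nonp} applies to $\Gamma$ with $b=O(\log^2n)$ and $r=O(\lambda)$, so that $(2b+8)^r\le\Lambda$.

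The orbits of subgroups of $N$ on $\Sigma_j$ have $p$-power size. Adding generators one at a time, we therefore find $T_0\subseteq T$ with $|T_0|\le\log_2n$ such that $\gen{T_0}$ is transitive on the $N$-orbit of $\alpha$. By Schreier's lemma, $N_\alpha$ is generated by elements $vtw^{-1}$, where $t\in T$ and $v,w$ are words in $T_0$ of length less than $m_j$. Lemma~\ref{lem:nonp} gives a word $u_0$ of length at most $\Lambda$ in these elements that is not a $p$-element. So there is $T_1\subseteq T$ such that
\[
|T_1|\le2\Lambda,\qquad u_0\in H:=\gen{T_1},\qquad\ell_{T_1}(u_0)\le2\Lambda m_j .
\]

Let $k$ be the largest power of $p$ not exceeding $\mu$. The $k$th power of any element of $N$ acts trivially on $\Pi$. Let $a$ be maximal with $m_a\le\Theta$, and note that $a<s$.

\emph{Case 1: for some $u\in T_1\cup H'$, the power $u^k$ acts nontrivially on $\Sigma_a$.}
By (F4), $u$ is a product of $O(\Lambda^4)$ conjugates under $H$ of elements of $T_1^{\pm1}$. Apply Lemma~\ref{lem:moves}(c) to $\Sigma_a$, at a block of $\Sigma$ inside which $u^k$ acts nontrivially. We obtain $\tilde u\in N$ of length $O(\Lambda^4)\kappa|\Sigma|$ with $g=\tilde u^k\ne1$. Then $(\gen{g^Q},\Pi)$ is a pair, and its cost is at most $O(A\Lambda^4)\kappa\le\Lambda^5\kappa\le\mu^\eps\kappa$.

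\emph{Case 2: there is no such $u$.}
Then the exponent of $H^{\Sigma_a}$ divides $k^2$. Let $i\ge a$ be maximal such that the exponent of $H^{\Sigma_i}$ divides $k^2$. Put $i'=\min(i+1,s)$ and $m=m_{i'}$, so that $m>\Theta$.

We claim that some $u\in H$ with $\ell_{T_1}(u)\le2\Lambda m$ has $u^{k^2}\ne1$. If $i\ge j$, take $u=u_0$. If $i<j$, then $H^{\Sigma_{i+1}}$ is a $p$-group whose exponent does not divide $k^2$, and we use Lemma~\ref{lem:poly}.

Now $g=u^{k^2}$ acts trivially on $\Sigma_i$, so $(\gen{g^Q},\Sigma_i)$ is a pair. By Lemma~\ref{lem:moves}(b) there is a pair $(N^*,\Sigma_{i'})$ with $L(N^*)\le2A\Lambda^2k^2m\,L(N)$. Its cost is at most $2A\Lambda^2\Phi^2\kappa\le\Theta^\eps\kappa\le m^\eps\kappa$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $(N,\Sigma)$ be a pair of cost $\kappa$ with $|\Omega:\Sigma|>\Theta^2$. Then there is a pair $(N^*,\Sigma^*)$ with $\Sigma^*>\Sigma$ whose cost is at most $|\Sigma^*:\Sigma|^{3\eps}\kappa$.
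\end{proposition}
\begin{proof}
We begin by fixing constants, which depend only on $A$ and $\eps$. Let $C_1$ be the constant of Theorem~\ref{thm:law}. Choose $C_2$ such that $(\log2d)^B\le C_2d^\eps$ for all $d\ge2$, and choose $M\ge2$ with $M^\eps\ge3cAC_1C_2$. For each of the finitely many transitive soluble groups of degree at most $M$, fix a law as in Theorem~\ref{thm:law}. Choose $h$ so that none of these words is a law in any finite soluble group of Fitting height at least $h$.

We may assume that the blocks of $\Sigma$ are the orbits of $N$ on $\Omega$, since otherwise the orbit partition will serve as $\Sigma^*$. Take an unrefinable chain $\Sigma=\Sigma_0<\dots<\Sigma_s=\Omega$, and put $m_i=|\Sigma_i:\Sigma|$. Let $j$ be maximal with $m_j\le\Phi$, and put $\Pi=\Sigma_j$.

If $m_j^B\le\Phi^{1/2}$, then Lemma~\ref{lem:moves}(a) and (b) give a pair $(N^*,\Sigma_{j+1})$ with
\[
L(N^*)\le\Phi^{1/2}\Lambda\,L(N)\le m_{j+1}L(N).
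\]
This pair has cost at most $\kappa$. So we may assume that $m_j>\Phi^{1/(2B)}$.

\emph{Case 1: $N^\Pi$ has Fitting height greater than $h$.}
Then for some $\alpha\in\Sigma$ the image of $N$ in the local group $W=Q(\Sigma,\Pi)$ at $\alpha$ has height greater than $h$. So some $t\in N$ with $\ell_X(t)\le L(N)$ has image outside $F_h(W)$. Lemma~\ref{lem:conj} gives a subgroup $S\le W$ of height at least $h$. By Lemma~\ref{lem:moves}(c), each element of $S$ is induced by an element of $N$ of length at most $3c\kappa|\Sigma|$.

Let $i$ be maximal with $m_i\le M$, and let $w$ be the chosen law for $Q(\Sigma,\Sigma_i)$. Since $w$ is not a law in $S$, it has a value $g\ne1$ in $N$ with
\[
\ell_X(g)\le3cC_1M^{1+\eps}\kappa|\Sigma| .
\]
Every value of $w$ in $N$ acts trivially on $\Sigma_i$, so $(\gen{g^Q},\Sigma_i)$ is a pair. Put $m=m_{i+1}>M$. Lemma~\ref{lem:moves}(b) gives a pair $(N^*,\Sigma_{i+1})$ with
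\[
L(N^*)\le AC_2m^\eps\ell_X(g)\le m^{1+3\eps}\kappa|\Sigma|,
\]
as required.

\emph{Case 2: $N^\Pi$ has Fitting height at most $h$.}
For $0\le i\le h$, let $\Pi_i$ be the system given by the orbits of $F_{h-i}(N^\Pi)$ on $\Pi$, and put $\mu_i=|\Pi_i:\Sigma|$. Thus $\Pi_0=\Sigma$ and $\Pi_h=\Pi$. Put $R=10B^2/\eps$. There is an $i<h$ with
\[
\mu:=\mu_{i+1}\ge(\Lambda\mu_i)^R,
\]
since otherwise $\log m_j=\log\mu_h=O(\lambda^3)$, contrary to $m_j>\Phi^{1/(2B)}$.

Consider the kernel of $N$ on $\Pi_i$, acting on $\Pi_{i+1}$. The image of $F_{h-i}(N^\Pi)$ is a nilpotent normal subgroup of it with the same orbits, so Lemma~\ref{lem:nilp} applies. By Lemma~\ref{lem:moves}(a), followed by \eqref{eq:derived} with $r=O(\lambda)$, we obtain a pair $(N_1,\Pi_i)$ such that $\bar N_1=N_1^{\Pi_{i+1}}$ is nilpotent and
\[
L(N_1)\le\Lambda\mu_i^BL(N)\le\mu^{B/R}L(N).
\]
Let $\delta$ be the derived length of $\bar N_1$. If $(4A)^\delta\le\mu^{1/2}$, then by \eqref{eq:derived} the pair $(N_1^{(\delta)}V,\Pi_{i+1})$ has cost at most $\kappa$, and we are done.

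Otherwise choose a prime $p$ such that $O_p(\bar N_1)$ has derived length $\delta$. By the choice of $B$, its orbits have size greater than $\mu^{1/(2B)}$. Let $\Pi'\ge\Pi_i$ be the system given by the orbits of $O_{p'}(\bar N_1)$. Then $N_1^{\Pi'}$ is a $p$-group, and its orbits have the same size as those of $O_p(\bar N_1)$ on $\Pi_{i+1}$. Hence
\[
\Lambda^{5/\eps}\le\mu^{1/(2B)}\le|\Pi':\Pi_i|\le\Phi .
\]
Also $|\Omega:\Pi_i|>\Theta^2/\Phi\ge\Theta$, so Lemma~\ref{lem:cross} applies to $(N_1,\Pi_i)$ and $\Pi'$. It gives a pair $(N^*,\Sigma^*)$ with $m=|\Sigma^*:\Pi_i|\ge\mu^{1/(2B)}$ and with cost at most
\[
m^\eps\mu^{B/R}\kappa\le m^{2\eps}\kappa\le|\Sigma^*:\Sigma|^{2\eps}\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Start with $Q$ and the system with one block, a pair of cost $E$. Apply Proposition~\ref{prop:step} until $|\Omega:\Sigma|\le\Theta^2$. The resulting pair $(N,\Sigma)$ has cost at most $E|\Sigma|^{3\eps}$, so $L(N)\le En^{1+3\eps}$. By Lemma~\ref{lem:moves}(a), a further factor $\Theta^{2B}$ takes us to a nontrivial normal subgroup acting trivially on $\Omega$. That subgroup has derived length $O(\lambda)$, so \eqref{eq:derived} gives
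\[
L(V)\le\Lambda\Theta^{2B}En^{1+3\eps}\le n^{1+4\eps}.\qedhere
\]
\end{proof}

The main theorem now follows as in \cite{EM}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\gamma_X(n)\preceq\exp(n^\beta)$ with $\beta<1/2$, but that $G$ is not virtually nilpotent. By Corollary~\ref{cor:milnor}, $G$ has a Milnor constant $A$. In particular every $G^{(k)}$ is finitely generated, so every $G/G^{(k)}$ is polycyclic and hence residually finite. Thus $G$ is residually a finite soluble group. By Theorem~\ref{thm:wilson}, it has finite soluble quotients with self-centralizing minimal normal subgroups $V$ of arbitrarily large rank $n$.

Choose $\eps>0$ with $(2+\eps)\beta<1$. For large $n$, Theorem~\ref{thm:finite} shows that $V$ has a basis consisting of elements of length at most $n^{1+\eps}$. Then $\gamma_X(n^{2+\eps})\ge2^n$ by Lemma~\ref{lem:chain}(a). For large $n$ this contradicts the growth hypothesis.
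\end{proof}

\section{Stronger gap conjectures}

The statement $\Gap^*(\beta)$ asserts that $\gamma_X(n)\succeq\exp(n^\beta)$ whenever $G$ is not virtually nilpotent. For residually soluble groups it was left open in \cite[Section~5]{EM} for every $\beta>0$. Theorem~\ref{thm:uniform} and the Milnor--Wolf theorem together establish it for $\beta=1/8.16$. For insoluble groups the bound is moreover independent of the group and of the generating set.

The proof builds a long chain of subgroups with short generators inside a nilpotent section. It adapts P.~Hall's argument that the derived factors of a $p$-group grow exponentially~\cite{Hall}.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $h\ge1$ be an integer and put $L_0=4^9h^{7.16}$. It suffices to prove that $\gamma_X(hL_0)\ge2^h$, so suppose otherwise. Write $L^+(H)=L(H)+h$. If $H$ and $K$ are normal subgroups of $G$, or of a quotient of $G$, then Lemma~\ref{lem:chain}(b) gives
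\begin{equation}\label{eq:plus}
L^+([H,K])\le2L^+(H)+2L^+(K),
\end{equation}
provided that the right side is at most $L_0$.

Let $r=\lfloor5\log_9h+6\rfloor$, $j=\lceil\log_2h\rceil$ and $k=r+j$. Then $4^k\le4^7h^{5.16}$. By \eqref{eq:plus},
\[
L^+(G^{(i)})\le2h\cdot4^i\le L_0\qquad(0\le i\le k+1).
\]
So $G/G^{(k+2)}$ is polycyclic. The derived series of $G$ is strictly decreasing, since $G$ is residually soluble and insoluble. Therefore $G$ has a finite quotient $Q$ of derived length exactly $k+2$.

By Lemma~\ref{lem:chain}(a), each factor $Q^{(i)}/Q^{(i+1)}$ is generated by fewer than $h$ elements. Hence all chief factors of $Q$ have rank less than $h$. By (F1), $N=Q^{(r)}$ centralizes all of them, so $N$ is nilpotent. Write $N_a=N^{(a)}$, and note that $N_{j+1}\ne1$.

For $0\le t\le2^j$, write $t=2^{a_1}+\dots+2^{a_s}$ with $a_1>\dots>a_s$, and define
\[
U_t=[N_j,N_{a_1},\dots,N_{a_s}].
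\]
For every $H\nsgp Q$ and $a\ge1$, the three subgroups lemma gives $[H,N_a]\le[H,N_{a-1},N_{a-1}]$. Iterating, we get
\[
[H,N_a]\le[H,N_{a-1},N_{a-2},\dots,N_0,N_0].
\]
Comparing the binary expansions of $t$ and $t+1$, we deduce that $U_{t+1}\le[U_t,N]$. Since $U_{2^j}=N_{j+1}\ne1$ and $N$ is nilpotent, it follows that
\[
U_0>U_1>\dots>U_{2^j}.
\]
On the other hand $2^s\le2h$, so $s$ applications of \eqref{eq:plus} give
\[
L^+(U_t)\le3\cdot2^s\cdot2h\cdot4^k\le12\cdot4^7h^{7.16}\le L_0 .
\]
As $2^j\ge h$, Lemma~\ref{lem:chain}(a) now gives $\gamma_X(hL_0)\ge2^h$, a contradiction.
\end{proof}

Two gaps remain between these results and the residually nilpotent case. The exponent in Theorem~\ref{thm:uniform} is presumably far from optimal, and Theorem~\ref{thm:main} omits $\beta=1/2$. Our method does not reach that endpoint, because Theorem~\ref{thm:finite} loses a factor $n^{o(1)}$ and the proof of Corollary~\ref{cor:milnor} breaks down there.

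\begin{question}
Does every finitely generated residually soluble group that is not virtually nilpotent satisfy $\gamma_X(n)\succeq\exp(n^{1/2})$?
\end{question}

\end{document}
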